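\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,tabularx}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\bdeg}{\operatorname{\beta deg}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
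\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\Dsg}{D_{\mathrm{sg}}}

\title[The Betti degree conjecture]{The Betti Degree Conjecture in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Betti degree conjecture of Avramov and Buchweitz predicts that a module of complexity $c$ over a
complete intersection has Betti degree at least $2^{c-1}$. We disprove it in characteristic $2$, the
one characteristic not reached by the counterexamples of Iyengar and Walker. In every positive
characteristic we determine its exact range: it is true for $c\le3$ and false for each $c\ge4$.
Betti degrees as small as $2^{\lceil c/2\rceil+1}$ occur, already over group algebras of abelian
$p$-groups. To find them we apply the Tate construction to the $p$th tensor power of a matrix
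factorization. The potential cancels, and the result has only twice the size of a Frobenius
pullback.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Over a local complete intersection most free resolutions are infinite, and lower bounds on total
ranks give way to lower bounds on growth. Let $M$ be a finitely generated module of infinite
projective dimension over such a ring $R$. By theorems of Gulliksen~\cite{Gulliksen} and
Avramov~\cite{Avramov}, its Betti numbers satisfy
\[
 \beta_i^R(M)\ \sim\ \frac{\bdeg_R(M)}{2^{c-1}}\cdot\frac{i^{c-1}}{(c-1)!}\qquad(i\to\infty)
\]
for positive integers $c$ and $\bdeg_R(M)$, the \emph{complexity} and the \emph{Betti degree} of
$M$. The residue field of an Artinian complete intersection of codimension $c$ has complexity $c$
and Betti degree $2^{c-1}$. Avramov and Buchweitz~\cite{AB} conjectured that no module does better:
\[
 \bdeg_R(M)\ \ge\ 2^{c-1}.
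\]
This is the \emph{Betti degree conjecture}, the asymptotic counterpart of the total rank conjecture.
It is known for $c\le2$; see~\cite{AB}.

Iyengar and Walker~\cite{IW} refuted it for $c\ge8$ when the residual characteristic is not $2$.
Their construction also refuted, under the same restriction, the total rank conjecture for complexes
and the algebraic form of Carlsson's conjecture. VandeBogert~\cite{VandeBogert} recently showed that
the restriction is necessary for those two statements, by proving them over regular rings of
characteristic $2$ and for elementary abelian $2$-groups. One might expect the Betti degree
conjecture to survive in characteristic $2$ as well. We show that it fails there by an exponential
factor.

\begin{thmintro}\label{thm:small}
Let $k$ be a field of characteristic $p>0$ and let $c\ge1$. There is an integer $N$ such that every
Artinian complete intersection $k[[x_1,\dots,x_c]]/(f_1,\dots,f_c)$ whose relations $f_i$ have order
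at least $N$ has a module of complexity $c$ and Betti degree $2^{\lceil c/2\rceil+1}$.
\end{thmintro}

This contradicts the conjecture for $c\ge6$. Further arguments decide the remaining complexities.

\begin{thmintro}\label{thm:range}
In each positive characteristic, the Betti degree conjecture holds in complexity $c$ if and only if
$c\le3$. More precisely:
\begin{enumerate}
\item Over any local complete intersection, a module of complexity $c\ge1$ has Betti degree at least
$\min\{2^{c-1},4\}$.
\item Over every field of positive characteristic there are Artinian complete intersections with a
module of complexity $4$ and Betti degree $6$, and with a module of complexity $5$ and Betti
degree~$8$.
\end{enumerate}
\end{thmintro}

The proof of Theorem~\ref{thm:small} has two further consequences. The first provides explicit
rings, such as the group algebra of $(\Z/8)^c$ in characteristic $2$.

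\begin{corintro}\label{cor:groups}
Let $k$ have characteristic $p>0$, let $q>2p$ be a power of $p$, and put $\Pi=(\Z/q)^c$ with
$c\ge1$. Some finite-dimensional $k\Pi$-module $V$ satisfies
\[
 \lim_{i\to\infty}\frac{\dim_kH^i(\Pi,V)}{\dim_kH^i(\Pi,k)}\ =\ 2^{\,2-\lfloor c/2\rfloor}.
\]
\end{corintro}

\begin{corintro}\label{cor:hypersurfaces}
Over a field of positive characteristic, every power series of sufficiently high order in $d\ge1$
variables has a reduced matrix factorization of size $2^{\lceil d/2\rceil}$.
\end{corintro}

For comparison, the factorization attached to the residue field has size $2^{d-1}$, and the
conjecture of Buchweitz, Greuel, and Schreyer~\cite{BGS} predicts size at least
$2^{\lceil d/2\rceil-1}$ for an isolated singularity. Table~\ref{tab:status} summarizes the status of
the Betti degree conjecture. We do not determine the least possible Betti degree for $c\ge4$, and in
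characteristic $0$ we leave $c=4,5,6$ undecided.

\begin{table}[t]
\caption{The Betti degree conjecture in complexity $c$.}
\label{tab:status}
\centering
\footnotesize
\renewcommand{\arraystretch}{1.15}
\begin{tabularx}{\textwidth}{@{}l>{\raggedright\arraybackslash}X>{\raggedright\arraybackslash}X@{}}
\toprule
Characteristic & Earlier results & This paper\\
\midrule
$2$ & True for $c\le2$; otherwise open. & True for $c\le3$; false for $c\ge4$.\\
Odd & True for $c\le2$; false for $c\ge8$~\cite{IW}. & True for $c\le3$; false for $c\ge4$.\\
$0$ & True for $c\le2$; false for $c\ge8$~\cite{IW}.
 & True for $c\le3$; false for $c\ge7$ (Example~\ref{ex:zero}).\\
\bottomrule
\end{tabularx}
\end{table}

The small examples come from the central idea of~\cite{VandeBogert}: the Tate construction on a
tensor square is governed by the Frobenius pullback. There it is applied to differential modules with
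a free flag and gives lower bounds. We apply it to a matrix factorization $(E,\delta)$, where
$\delta^2=g$ need not vanish. The induced operator $\partial$ on $E^{\otimes p}$ has square $pg=0$, so
the Tate construction $T(E)$ for the cyclic group of order $p$ is still a $2$-periodic complex. It is
defined in Section~\ref{sec:tate}.

\begin{thmintro}\label{thm:tate}
Let $(Q,\fn,k)$ be a Noetherian local ring of prime characteristic $p$, and let $E$ be a reduced
matrix factorization of size $s$ of an element $g\in\fn$.
\begin{enumerate}
\item Each of the two homology groups of $T(E)\otimes_Qk$ is isomorphic to the Frobenius pullback of
the vector space $E\otimes_Qk$. Hence $T(E)$ is homotopy equivalent to a reduced periodic complex of
size~$2s$.
\item If $E_\fp$ is contractible for a prime $\fp$, then so is $T(E)_\fp$.
\end{enumerate}
\end{thmintro}

A Koszul factorization uses two variables each time its size doubles, whereas a Koszul complex uses
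only one. Theorem~\ref{thm:tate} transfers this saving to periodic complexes with homology of finite
length. We deform such a complex to a factorization of the generic combination
$f_1+t_2f_2+\dots+t_cf_c$ of the relations. The deformation converges only after completion, but its
direct sum with its shift descends to the uncompleted ring. There, sizes of factorizations are Betti
degrees. For Theorem~\ref{thm:range}(2) we show that the obstruction to descent is torsion, and kill
it by adjoining a variable.

Several ingredients are borrowed. The dictionary between modules over a complete intersection and
factorizations of the generic hypersurface is due to Eisenbud~\cite{Eisenbud}, Orlov~\cite{Orlov06},
and Burke--Walker~\cite{BW}; we derive the numerical form that we need. Descent rests on Thomason's
classification of dense subcategories~\cite{Thomason}, and its connection with $K_{-1}$ is explained
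by Pavic and Shinder~\cite{PS}. Cyclic tensor powers of factorizations were used by Brown, Miller,
Thompson, and Walker~\cite{BMTW} to define Adams operations, and the calculation of Tate cohomology in
Lemma~\ref{lem:fiber} is classical; see Kaledin~\cite{Kaledin}. The smallest case of our construction
recovers an example of Avramov, Buchweitz, and Iyengar~\cite{ABI}. Related uses of Frobenius powers
of matrices occur in the vector bundles of Kumar, Peterson, and Rao~\cite{KPR}.

\section{The generic hypersurface and the Betti degree}\label{sec:deduce}

In this section we deduce the other results of the introduction, taking Theorem~\ref{thm:tate} for
granted. Rings are commutative and Noetherian, and modules are finitely generated.

A \emph{factorization} of $w\in A$ is a $\Z/2$-graded module $E=E_0\oplus E_1$, with $E_0$ and $E_1$
free of the same rank, together with an odd endomorphism $\delta$ such that $\delta^2=w$. The common
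rank is the \emph{size} of $E$. A factorization of $0$ is a \emph{periodic complex}. We write
$\{a,b\}$ for the factorization of $ab$ of size one with maps $a$ and $b$. The tensor product, with
Koszul signs, of factorizations of $w$ and $w'$ of sizes $s$ and $s'$ is a factorization of $w+w'$ of
size $2ss'$. Thus the \emph{Koszul factorization} $\bigotimes_{i=1}^m\{a_i,b_i\}$ has size $2^{m-1}$,
and multiplication by each $a_i$ and $b_i$ on it is null-homotopic.

Suppose $(A,\fm,K)$ is local. We call $E$ \emph{reduced} if $\delta(E)\subseteq\fm E$. Row and column
operations decompose any factorization into a reduced one and copies of $\{1,w\}$ and $\{w,1\}$. It
is contractible exactly when the reduced part is zero. For $w\in\fm$ the reduced part has size
\[
 s(E)=\tfrac12\dim_KH(E\otimes_AK),
\]
a homotopy invariant. We call $E$ \emph{isolated} if $E_\fp$ is contractible for all primes
$\fp\ne\fm$. When $A$ is regular and $0\ne w\in\fm$, taking cokernels identifies the homotopy
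category of factorizations of $w$ with the stable category of maximal Cohen--Macaulay
$A/(w)$-modules~\cite{Eisenbud}, and so with the singularity category $\Dsg(A/(w))$.

\begin{lemma}\label{lem:deform}
Let $P$ be a reduced isolated periodic complex of size $s$ over a local ring $(Q,\fn)$. There is an
integer $N\ge2$ with the following property. If $Q\to(A,\fm)$ is a flat local map with $A$ complete
and $\fn A=\fm$, then every $w\in\fm^N$ has a reduced factorization of size $s$.
\end{lemma}

\begin{proof}
Let $D$ be the differential of $P$, and let $Z$ be the module of cycles in the complex
$\mathcal E=\End_Q(P)$, whose differential is the graded commutator $[D,-]$. Since $P$ is isolated,
a power of $\fn$ annihilates $H(\mathcal E)$. Together with the Artin--Rees lemma this gives $a\ge1$
such that
\[
 Z\cap\fn^{j+a}\mathcal E\ \subseteq\ [D,\fn^j\mathcal E]\qquad\text{for all }j\ge0.
\]
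By flatness the same inclusions hold in $\mathcal E_A=\mathcal E\otimes_QA$. Put $N=2a+1$. We choose
odd elements $\epsilon_j\in\fm^{j+a}\mathcal E_A$ with
\[
 [D,\epsilon_1]=w,\qquad [D,\epsilon_j]=-\sum_{i=1}^{j-1}\epsilon_i\epsilon_{j-i}\quad(j\ge2).
\]
This is possible by induction. The $j$th right side lies in $\fm^{j+2a}\mathcal E_A$, and it is a
cycle: on applying $[D,-]$, the two terms containing $w$ cancel, and each triple product occurs twice
with opposite signs. The series $\delta=D+\sum_j\epsilon_j$ converges, has entries in $\fm$, and
satisfies $\delta^2=w$.
\end{proof}

Now let $(Q,\fn,k)$ be local, let $f_1,\dots,f_c\in\fn$ be a regular sequence with $c\ge1$, and put
$R=Q/(f)$. Set
\[
 S=Q[\chi_1,\dots,\chi_c],\qquad |\chi_i|=2,\qquad W=\sum_i\chi_if_i.
\]
A \emph{graded factorization} is a finite graded free $S$-module $G$ with an endomorphism $\delta$
of degree $1$ such that $\delta^2=W$. Then $G/(f)G$ is a cochain complex of finite free $R$-modules,
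zero in sufficiently negative degrees. Put
\[
 O=Q[t_2,\dots,t_c]_{\fn Q[t_2,\dots,t_c]},\qquad t_1=1,\qquad w=\sum_it_if_i.
\]
The residue field of $O$ is $K=k(t_2,\dots,t_c)$. Base change along $\chi_i\mapsto t_i$ is exact on
graded $S$-modules, and takes $G$ to a factorization $G_O$ of $w$.

\begin{lemma}\label{lem:degree}
Let $M$ be an $R$-module and $G$ a graded factorization. Suppose that, for some $j$ and all
$i\gg0$, one has $\Ext^i_R(M,k)\cong H^{i+j}(G\otimes_Qk)$. Then
\[
 \lim_{z\to1}\,(1-z^2)^c\sum_i\beta_i^R(M)z^i\ =\ 2s(G_O).
\]
In particular, $M$ has complexity $c$ if and only if $s(G_O)>0$, and then $\bdeg_R(M)=s(G_O)$.
\end{lemma}

\begin{proof}
The limit is the rank of the finite graded $k[\chi_1,\dots,\chi_c]$-module $H(G\otimes_Qk)$. By
exactness of dehomogenization and localization, this rank is $\dim_KH(G_O\otimes_OK)$.
\end{proof}

We shall also use the hypersurface $X\subset\PP^{c-1}_Q=\Proj S$ defined by $W$. For $c\ge2$, its
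restriction $X_U$ over $U=\Spec Q\setminus V(f)$ is the projectivization of a vector bundle of rank
$c-1$. For $c=1$ that restriction is empty.

In the next three statements, $Q=k[[x_1,\dots,x_c]]$ and $f_1,\dots,f_c\in\fn^2$. Thus $R$ is
Artinian and Gorenstein, $O$ is regular, and $\widehat O=K[[x_1,\dots,x_c]]$.

\begin{proposition}\label{prop:realize}
For every factorization $E$ of $w$ over $O$ with $s(E)>0$, there is an $R$-module of complexity $c$
and Betti degree $s(E)$.
\end{proposition}

\begin{proof}
Clear denominators in the matrix $E_1\to E_0$ and homogenize it. This gives a graded $S/(W)$-module
$L$, concentrated in even degrees, with $L\otimes_SO\cong\coker(E_1\to E_0)$. Since $S$ has finite
global dimension, a sufficiently high even syzygy of $L$ over $S/(W)$ has a graded free
$S$-resolution of length at most one. A null-homotopy for $W$ on this resolution makes it a graded
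factorization $G$. The cokernel of $G_O$ is an even syzygy of the cokernel of $E$, so the two are
stably isomorphic. Hence $G_O$ and $E$ are homotopy equivalent.

We claim that $G/(f)G$ has bounded cohomology. Let $\Lambda$ be the Koszul complex on $f$ over $Q$,
with generators $e_i$ of degree $-1$ and differential $\kappa$. On $\Lambda\otimes_QG$, with Koszul
signs, the operator
\[
 D=\kappa+\delta-\sum_i\chi_ie_i
\]
has square $W-\sum_i\chi_if_i=0$. The projection to $G/(f)G$ is a chain map. Filter by the degree in
$G$; this filtration is finite in each total degree, and only $\kappa$ survives on the associated
graded complex. The projection is therefore a quasi-isomorphism. Contraction against $e_i$ is a
null-homotopy for $-\chi_i$. So the cohomology is a finite graded $S$-module annihilated by all
$\chi_i$, which proves the claim.

As $R$ is self-injective, the complex $F=\Hom_R(G/(f)G,R)$ is exact in degrees above some $j$. It
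then gives a free resolution of $M=\coker(F_{j+1}\to F_j)$, and
$\Ext_R^i(M,k)=H^{i+j}(G\otimes_Qk)$ for $i\ge1$. Lemma~\ref{lem:degree} completes the proof.
\end{proof}

Let $\cT$ be the homotopy category of factorizations of $w$ over $\widehat O$. Call an object of
$\cT$ \emph{algebraic} if it is isomorphic in $\cT$ to the completion of a factorization over $O$.
Completion preserves $s(-)$, so Proposition~\ref{prop:realize} applies to algebraic objects. Let
$\Gamma$ be the quotient of $K_0(\cT)$ by the classes of algebraic objects.

\begin{lemma}\label{lem:descent}
An object $E$ of $\cT$ is algebraic if and only if its class in $\Gamma$ is zero. In particular,
$E\oplus E[1]$ is always algebraic. If $k$ has characteristic $p>0$ and the $f_i$ are forms of the
same degree, then $\Gamma$ is a $p$-primary torsion group.
\end{lemma}

\begin{proof}
We use the following theorem; see~\cite[Appendix~A]{KMV} and~\cite{Orlov11}. If $B$ is a Gorenstein
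ring of finite dimension whose only singular point is a maximal ideal $\fm$, then
$\Dsg(B)\to\Dsg(\widehat{B_\fm})$ is fully faithful and identifies its target with the idempotent
completion of its source. It applies to $O/(w)$, whose local rings at nonmaximal primes are local
rings of the regular scheme $X_U$. Thus the algebraic objects form a strictly full triangulated
subcategory of $\cT$, and every object is a summand of one of them. By Thomason's
theorem~\cite[Theorem~2.1]{Thomason}, an object belongs to such a subcategory exactly when its class
lies in the image of the Grothendieck group of the subcategory. Since $[E[1]]=-[E]$, the first two
assertions follow.

For the last, put $B=K[x_1,\dots,x_c]/(w)$. This is a nonnegatively graded ring with $B_0=K$. It is
regular away from the origin by the same projective bundle argument, so $\cT$ is the idempotent
completion of $\Dsg(B)$. The localization sequence in nonconnective $K$-theory~\cite{Schlichting}
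contains an exact sequence
\[
 G_0(B)\longrightarrow K_0(\cT)\longrightarrow K_{-1}(B).
\]
Objects coming from $B$ are algebraic, because $B\to\widehat O/(w)$ factors through the flat map
$B\to O/(w)$. So $\Gamma$ is a subquotient of $K_{-1}(B)$. By Weibel~\cite{Weibel}, the functor
$K_{-1}(-)[1/p]$ is invariant under polynomial extensions of $\Ff_p$-algebras. The map $B\to B[u]$
sending a homogeneous element $b$ to $bu^{\deg b}$ joins the identity to the projection onto $B_0$.
Consequently $K_{-1}(B)[1/p]=K_{-1}(K)[1/p]=0$.
\end{proof}

Passing to $E\oplus E[1]$ doubles the size. When $\Gamma$ is torsion, the same doubling can also
raise the complexity.

\begin{proposition}\label{prop:variable}
Suppose $k$ has characteristic $p>0$ and the $f_i$ are forms of the same degree. If $w$ has a reduced
factorization $E$ of size $s>0$ over $\widehat O$, then for all large $n$ the ring $R[v]/(v^n)$ has a
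module of complexity $c+1$ and Betti degree $2s$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:descent} there is $q\ge1$ with $q[E]=0$ in $\Gamma$. Let $n>q$. Form $O'$, $K'$,
$\cT'$, and $\Gamma'$ from $Q[[v]]$ and the sequence $f_1,\dots,f_c,v^n$, and write $t=t_{c+1}$. For
$1\le j\le q$, define an exact functor
\[
 \Theta_j\colon\cT\longrightarrow\cT',\qquad
 \Theta_j(Y)=\bigl(Y\otimes_{\widehat O}\widehat{O'}\bigr)\otimes\{v^j,tv^{n-j}\}.
\]
It preserves algebraic objects, so it induces a homomorphism $\Gamma\to\Gamma'$. Over $K'[[v]]$ the
factorization $\{v^j,tv^{n-j}\}$ corresponds to the module $K'[[v]]/(v^j)$. The exact sequences
\[
 0\longrightarrow K'\longrightarrow K'[[v]]/(v^{j+1})\longrightarrow K'[[v]]/(v^j)\longrightarrow0
\]
therefore give exact triangles $\Theta_1E\to\Theta_{j+1}E\to\Theta_jE\to\Theta_1E[1]$ for $j<q$. It
follows that $[\Theta_qE]=q[\Theta_1E]=0$ in $\Gamma'$, and so $\Theta_qE$ is algebraic. It is
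reduced of size $2s$, and Proposition~\ref{prop:realize} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small} and Corollary~\ref{cor:hypersurfaces}]
Let $Q=k[[x_1,\dots,x_c]]$ and $m=\lceil c/2\rceil$. Choose elements $a_1,b_1,\dots,a_m,b_m$
generating $\fn$. The Koszul factorization $\bigotimes_i\{a_i,b_i\}$ is reduced and isolated, of size
$2^{m-1}$. By Theorem~\ref{thm:tate}, the reduced part of its Tate construction is an isolated
periodic complex of size $2^m$. Let $N$ be the integer that Lemma~\ref{lem:deform} assigns to this
complex. Taking $A=Q$ in that lemma proves Corollary~\ref{cor:hypersurfaces}, with $d=c$.

If $f_1,\dots,f_c\in\fn^N$ is a regular sequence, take $A=\widehat O$ instead. We obtain a reduced
factorization $E$ of $w$ of size $2^m$. By Lemma~\ref{lem:descent} the sum $E\oplus E[1]$ is
algebraic. Proposition~\ref{prop:realize} turns it into a module of complexity $c$ and Betti degree
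$2^{m+1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Here $k\Pi\cong k[[x_1,\dots,x_c]]/(x_1^q,\dots,x_c^q)$, and the deformation can be written down. Put
$r=\lfloor c/2\rfloor$ and $g=\sum_{i=1}^rx_{2i-1}x_{2i}$. We start from the identity
\begin{equation}\label{eq:frobenius}
 \sum_{i=1}^rx_{2i-1}^p\,x_{2i}^p-g\cdot g^{p-1}=0.
\end{equation}
In $K[[x,y]]$, every $e\in(x,y)^{2p+1}$ satisfies
\[
 x^py^p+e=(x^p+\alpha)(y^p+\beta)\qquad\text{for some }\alpha,\beta\in(x,y)^{p+1}.
\]
Indeed, each monomial of degree $j\ge2p+1$ is divisible by $x^p$ or $y^p$. So an error of order $j$
can be removed by changing $\alpha$ and $\beta$ in order $j-p$, which leaves an error of order at
least $j+1$. These corrections converge.

Apply this to $e=t_{2i-1}x_{2i-1}^q+t_{2i}x_{2i}^q$ for each $i$. By~\eqref{eq:frobenius},
\[
 w=\sum_{i=1}^r(x_{2i-1}^p+\alpha_i)(x_{2i}^p+\beta_i)-g\cdot g^{p-1},
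\]
with one more summand $x_c\cdot t_cx_c^{q-1}$ if $c$ is odd. This is a sum of $\lceil c/2\rceil+1$
products of nonunits, so $w$ has a reduced Koszul factorization of size $2^{\lceil c/2\rceil}$. As in
the preceding proof, we get a module $M$ of complexity $c$ and Betti degree
$2^{\lceil c/2\rceil+1}$. Let $V$ be its $k$-dual. Then $H^i(\Pi,V)=\Ext^i_{k\Pi}(M,k)$, and the
limit follows from $\bdeg_{k\Pi}(k)=2^{c-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
Theorem~\ref{thm:small} disproves the conjecture for $c\ge6$, so it suffices to prove (1) and (2).

(1) We may assume $c\ge2$. After a flat local extension, which preserves Betti numbers, a module $M$
of complexity $c$ is a module over a ring $Q/(f_1,\dots,f_c)$, where $Q$ is local, $f$ is a regular
sequence, and $M$ has finite projective dimension over $Q$; see~\cite{Avramov}
and~\cite[Theorem~5.10]{AGP}. The ring $Q$ need not be regular. A finite $Q$-free resolution of $M$
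has a system of higher homotopies for $f$, and the resulting $R$-free resolution of $M$ is dual to
$G/(f)G$ for a graded factorization $G$~\cite[\S7]{Eisenbud}. By Lemma~\ref{lem:degree}, the reduced
part $E$ of $G_O$ has size $s=\bdeg(M)\ge1$.

Sheafifying the odd-to-even component of $\delta$ gives an exact sequence
\begin{equation}\label{eq:sheaf}
 0\longrightarrow\mathcal G_1\longrightarrow\mathcal G_0\longrightarrow\cL\longrightarrow0
\end{equation}
on $\PP^{c-1}_Q$, where the $\mathcal G_i$ are sums of sheaves $\cO(j)$ and $\cL$ is a sheaf on $X$.
Differentiating $\delta^2=W$ with respect to $\chi_i$ shows that $f_i$ is null-homotopic on $G$. So
the factorization is locally contractible along $X_U$, and $\cL$ is locally free there.

Put $h=1-[\cO(-1)]$. By the projective bundle formula, the $K_0(U)$-modules $K_0(X_U)$ and
$K_0(\PP^{c-1}_U)$ are free on $1,h,\dots,h^{c-2}$ and $1,h,\dots,h^{c-1}$, respectively. Pushforward
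sends $h^j$ to $h^{j+1}$. By~\eqref{eq:sheaf}, the pushforward of $[\cL]$ has integer coordinates.
Hence $[\cL]\in K_0(X_U)$ is an integer combination of the classes $[\cO(j)]$. In particular,
$\cL|_{X_U}$ has constant rank, and its determinant is some $\cO(j)$.

Let $B=O/(w)$ and $Y=\Spec B\setminus V(f)$. The cokernels $L$ and $L'$ of the two matrices of $E$
are each minimally generated by $s$ elements, and there are exact sequences
\[
 0\to L'\to B^s\to L\to0,\qquad 0\to L\to B^s\to L'\to0.
\]
The pullback of $\cL$ to $\Spec B$ is the direct sum of $L$ and a free module. So $L|_Y$, and then
also $L'|_Y$, is a vector bundle of constant rank with trivial determinant. Call the ranks $r$ and
$r'$; their sum is $s$. The ideal $(f)B$ has grade $c-1$, so the two sequences show that $L$ and $L'$
have depth at least $c-1$ along it. As $c\ge2$, both embed in their modules of sections over $Y$.
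Thus $r,r'\ge1$ and $s\ge2$.

If $c\ge3$, then $L$, $L'$, and $B$ equal their modules of sections over $Y$. Were $r=1$, the bundle
$L|_Y$ would be trivial and $L$ would be isomorphic to $B$, contrary to $s\ge2$. The same applies to
$r'$. Hence $s\ge4$.

(2) For complexity $5$, take four variables and $f_i=x_i^q$, with $q>2p$ a power of $p$. The proof of
Corollary~\ref{cor:groups} gives a reduced factorization of $w$ of size $4$ over $\widehat O$.
Proposition~\ref{prop:variable} then gives Betti degree $8$.

For complexity $4$, take three variables and $f_i=x_i^4$. Let $\fm$ be the maximal ideal of
$\widehat O$, and for $a_1,a_2,a_3\in\fm^2$ consider
\begin{equation}\label{eq:matrix}
 \Phi=\begin{pmatrix}a_1&x_3&-x_2\\-x_3&a_2&x_1\\x_2&-x_1&a_3\end{pmatrix},\qquad
 \det\Phi=a_1x_1^2+a_2x_2^2+a_3x_3^2+a_1a_2a_3.
\end{equation}
The choice $a_i=t_ix_i^2$ gives $\det\Phi\equiv w$ modulo $\fm^6$. For $j\ge6$ one has
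$\fm^j=(x_1^2,x_2^2,x_3^2)\fm^{j-2}$. So an error in $\fm^j$ can be removed by changing the $a_i$
within $\fm^{j-2}$, and this changes $a_1a_2a_3$ only within $\fm^{j+2}$. In the limit
$\det\Phi=w$. Then $\Phi$ and its adjugate form a reduced factorization of size $3$, and
Proposition~\ref{prop:variable} gives Betti degree $6$.
\end{proof}

\begin{remark}
The descent step cannot be omitted. By Theorem~\ref{thm:range}(1) and
Proposition~\ref{prop:realize}, the factorization of size $3$ just constructed is not algebraic.
\end{remark}

\begin{remark}
Over the rings of Theorem~\ref{thm:small}, the Betti degree of any module of complexity $c$ is the
size of a reduced factorization for the isolated singularity $O/(w)$, by Lemma~\ref{lem:degree}. If
the bound conjectured in~\cite{BGS} holds over the imperfect field $K$, then the value in
Theorem~\ref{thm:small} is at most four times the minimum.
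\end{remark}

\section{The Tate construction of a matrix factorization}\label{sec:tate}

It remains to prove Theorem~\ref{thm:tate}. Let $A$ be a ring of prime characteristic $p$ and let
$(E,\delta)$ be a factorization of $g\in A$. Let $\delta_i$ denote $\delta$ acting on the $i$th
factor of $E^{\otimes p}$, with Koszul signs. These operators anticommute and have square $g$, so
$\partial=\sum_i\delta_i$ satisfies $\partial^2=pg=0$. The cyclic permutation $\sigma$ of the
factors, again with Koszul signs, commutes with $\partial$ and satisfies $\sigma^p=1$. Put
$\nu=1+\sigma+\dots+\sigma^{p-1}$ and define
\[
 T(E)=E^{\otimes p}\oplus E^{\otimes p}[1],\qquad
 D=\begin{pmatrix}\partial&1-\sigma\\ \nu&-\partial\end{pmatrix}.
\]
Since $(1-\sigma)\nu=0$, this is a periodic complex. The construction commutes with base change and
respects isomorphisms. For $p=2$ both maps of $T(E)$ are $\partial+(1+\sigma)$ on $E\otimes E$, which
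is the formula used in~\cite{VandeBogert} for differential modules.

\begin{lemma}\label{lem:fiber}
Let $V$ be a periodic complex with zero differential over a field $k$ of characteristic $p$. Each
homology group of $T(V)$ is isomorphic to the Frobenius pullback of $V$, and so has dimension
$\dim_kV$.
\end{lemma}

\begin{proof}
Choose a homogeneous basis $e_1,\dots,e_n$ of $V$. Up to sign, $\sigma$ permutes the tensor
monomials. The monomials other than the $e_i^{\otimes p}$ fall into orbits of length $p$, and so span
a free module over $k[\sigma]/(\sigma^p-1)$. On a free module the sequence alternating $1-\sigma$ and
$\nu$ is exact. The vector $e_i^{\otimes p}$ is fixed by $\sigma$, since $(-1)^{p-1}=1$ in $k$, so
both maps annihilate it. It occurs once in each summand of $T(V)$, with opposite parities. Thus each
homology group has a basis consisting of the classes of $e_1^{\otimes p},\dots,e_n^{\otimes p}$.
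These correspond to the basis $1\otimes e_i$ of the Frobenius pullback.
\end{proof}

\begin{lemma}\label{lem:acyclic}
If $V$ is an acyclic periodic complex over a field of characteristic $p$, then $T(V)$ is acyclic.
\end{lemma}

\begin{proof}
The complex $V$ is a sum of copies of $\{1,0\}$ and $\{0,1\}$, so it comes from a bounded acyclic
$\Z$-graded complex by reducing degrees modulo $2$. Hence $V^{\otimes p}$ comes from a bounded
acyclic complex of representations of $\langle\sigma\rangle$. Its canonical truncations give a finite
$\sigma$-stable filtration whose subquotients are two-term complexes with bijective differential.
Each subquotient has a contraction $\eta$ commuting with $\sigma$, namely the inverse of that
differential. On the corresponding subquotient of $T(V)$, the diagonal matrix $H$ with entries
$\eta$ and $-\eta$ satisfies $DH+HD=1$. So $T(V)$ has a finite filtration with acyclic subquotients.
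\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tate}]
Since $E$ is reduced, $E\otimes_Qk$ has zero differential and dimension $2s$. Now
$T(E)\otimes_Qk=T(E\otimes_Qk)$, so Lemma~\ref{lem:fiber} describes its homology and gives
$s(T(E))=2s$. This proves~(1).

For (2), write $E_\fp\cong\{1,g\}^a\oplus\{g,1\}^b$. As $g\in\fn$, there is a local homomorphism from
$A_0=\Ff_p[u]_{(u)}$ to $Q$ sending $u$ to $g$. Thus $E_\fp$ is obtained by base change from the
factorization $E'=\{1,u\}^a\oplus\{u,1\}^b$ over $A_0$. The closed fiber of $E'$ is acyclic, and so is
the closed fiber of $T(E')$, by Lemma~\ref{lem:acyclic}. Therefore $T(E')$ is contractible, as is its
base change $T(E)_\fp$.
\end{proof}

\begin{remark}
For $p=2$ and $E=\{x,y\}$, eliminating the two mixed tensors reduces the Tate differential to
\[
 \begin{pmatrix}xy&x^2\\y^2&xy\end{pmatrix}.
\]
This is the Frobenius pullback of $E$ with the potential added on the diagonal, and it is the
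differential module without a flag found in~\cite{ABI}. Identity~\eqref{eq:frobenius} expresses the
same cancellation of the potential for Koszul factorizations at every prime. The absence of a flag
is why our periodic complexes do not contradict the rank bound of~\cite{VandeBogert}.
\end{remark}

\begin{example}\label{ex:zero}
Lemma~\ref{lem:deform}, Proposition~\ref{prop:realize}, and the algebraicity of $E\oplus E[1]$ hold
over any field. So a reduced isolated periodic complex of size $s$ in $c$ variables always yields a
module of complexity $c$ and Betti degree $2s$. In four variables,
\[
 \{x_1^2,x_2^2\}\otimes\{x_3^2,-x_4^2\}\otimes\{x_3x_4-x_1x_2,\ x_3x_4+x_1x_2\}
\]
is such a complex of size $4$. In three variables, the matrix~\eqref{eq:matrix} with all $a_i=0$ and
its adjugate $(x_ix_j)$ form one of size $3$, their ranks being $2$ and $1$ away from the origin.
Tensor these two complexes in disjoint sets of variables, and then tensor with $\{x_j,0\}$ for
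$8\le j\le c$. The resulting Betti degree is $48\cdot2^{c-7}<2^{c-1}$. Thus in characteristic $0$ the
conjecture fails for every $c\ge7$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Avramov}
L.~L. Avramov, \emph{Modules of finite virtual projective dimension}, Invent. Math. \textbf{96}
(1989), 71--101.

\bibitem{AB}
L.~L. Avramov and R.-O. Buchweitz, \emph{Homological algebra modulo a regular sequence with special
attention to codimension two}, J. Algebra \textbf{230} (2000), 24--67.

\bibitem{ABI}
L.~L. Avramov, R.-O. Buchweitz, and S.~Iyengar, \emph{Class and rank of differential modules},
Invent. Math. \textbf{169} (2007), 1--35.

\bibitem{AGP}
L.~L. Avramov, V.~N. Gasharov, and I.~V. Peeva, \emph{Complete intersection dimension}, Publ. Math.
Inst. Hautes \'Etudes Sci. \textbf{86} (1997), 67--114.

\bibitem{BMTW}
M.~K. Brown, C.~Miller, P.~Thompson, and M.~E. Walker, \emph{Adams operations on matrix
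factorizations}, Algebra Number Theory \textbf{11} (2017), 2165--2192.

\bibitem{BGS}
R.-O. Buchweitz, G.-M. Greuel, and F.-O. Schreyer, \emph{Cohen--Macaulay modules on hypersurface
singularities II}, Invent. Math. \textbf{88} (1987), 165--182.

\bibitem{BW}
J.~Burke and M.~E. Walker, \emph{Matrix factorizations in higher codimension}, Trans. Amer. Math.
Soc. \textbf{367} (2015), 3323--3370.

\bibitem{Eisenbud}
D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group
representations}, Trans. Amer. Math. Soc. \textbf{260} (1980), 35--64.

\bibitem{Gulliksen}
T.~H. Gulliksen, \emph{A change of ring theorem with applications to Poincar\'e series and
intersection multiplicity}, Math. Scand. \textbf{34} (1974), 167--183.

\bibitem{IW}
S.~B. Iyengar and M.~E. Walker, \emph{Examples of finite free complexes of small rank and small
homology}, Acta Math. \textbf{221} (2018), 143--158.

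\bibitem{Kaledin}
D.~Kaledin, \emph{Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie},
Pure Appl. Math. Q. \textbf{4} (2008), 785--875.

\bibitem{KMV}
B.~Keller, D.~Murfet, and M.~Van den Bergh, \emph{On two examples by Iyama and Yoshino}, Compos.
Math. \textbf{147} (2011), 591--612.

\bibitem{KPR}
N.~Mohan Kumar, C.~Peterson, and A.~P. Rao, \emph{Construction of low rank vector bundles on
$\PP^4$ and $\PP^5$}, J. Algebraic Geom. \textbf{11} (2002), 203--217.

\bibitem{Orlov06}
D.~Orlov, \emph{Triangulated categories of singularities and equivalences between Landau--Ginzburg
models}, Sb. Math. \textbf{197} (2006), 1827--1840.

\bibitem{Orlov11}
D.~Orlov, \emph{Formal completions and idempotent completions of triangulated categories of
singularities}, Adv. Math. \textbf{226} (2011), 206--217.

\bibitem{PS}
N.~Pavic and E.~Shinder, \emph{$K$-theory and the singularity category of quotient singularities},
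Ann. K-Theory \textbf{6} (2021), 381--424.

\bibitem{Schlichting}
M.~Schlichting, \emph{Negative $K$-theory of derived categories}, Math. Z. \textbf{253} (2006),
97--134.

\bibitem{Thomason}
R.~W. Thomason, \emph{The classification of triangulated subcategories}, Compositio Math.
\textbf{105} (1997), 1--27.

\bibitem{VandeBogert}
K.~VandeBogert, \emph{Carlsson's conjecture and the generalized total rank conjecture in
characteristic two}, arXiv:2607.22844 (2026).

\bibitem{Weibel}
C.~A. Weibel, \emph{Mayer--Vietoris sequences and module structures on $NK_*$}, Algebraic $K$-theory
(Evanston, 1980), Lecture Notes in Math. \textbf{854}, Springer, 1981, 466--493.

\end{thebibliography}

\end{document}
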